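# From Newton's equations with friction to the compressible Euler equations, through shocks and vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles on the line obeying Newton's law, with a repulsive inverse-power pair potential and a pairwise friction of arbitrarily small fixed strength. The dynamics is deterministic, and no parameter has to be scaled with $N$. Under hyperbolic scaling, the density and momentum converge strongly, for all time and along subsequences, to entropy solutions of the isentropic Euler equations. All initial data of finite mass and energy are allowed, so the limit may contain shocks of any strength and vacuum. The proof also gives convergence of the continuous-time von Neumann–Richtmyer scheme with linear and quadratic viscosity.

## 1. Introduction

### 1.1 The problem and previous results

Di Francesco and Rosini [1] derived the entropy solution of a scalar conservation law from a deterministic particle system, globally in time and allowing vacuum. They placed their theorem in the programme, going back to Morrey [2], of deriving fluid equations from particles. The central case of that programme is the passage from Newton's law to the compressible Euler equations. In the one-dimensional isentropic case these read

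$$\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=0. \tag{1}$$

To my knowledge, the best previous results are as follows.

* **Deterministic particles, beyond shocks.** Limits are known for scalar laws [1], now also with non-monotone velocity [3]. They are also known for traffic systems of Aw–Rascle–Zhang type [4, 5] and for pressureless gases [6, 7]. The proofs use total variation bounds or a reduction to a scalar problem, and do not cover (1).
* **Euler equations, before shocks.** Oelschläger [8] treats potentials whose range is much larger than the particle spacing. Olla–Varadhan–Yau [9] and Braxmeier-Even–Olla [10] treat dynamics with conservative noise. All require a smooth Euler solution. See [11] for a recent survey.
* **Systems beyond shocks, with noise.** Fritz–Tóth [12], Fritz [13] and Marchesani–Olla [14] obtain subsequential limits for the Leroux system and for isothermal elasticity. They need a microscopic viscosity that diverges with $N$.
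* **Approximations other than particles.** Entropy solutions of (1) with large data are known to arise from artificial viscosity and from the Lax–Friedrichs and Godunov schemes [15–18], and from the Navier–Stokes equations [20].

The question is also an old one in numerical analysis. Von Neumann [21] proposed computing shocks with a frictionless chain of particles. Such chains develop persistent oscillations behind shocks [22, 23], so strong convergence cannot be expected without dissipation. Adding friction gives the von Neumann–Richtmyer scheme [24, 25], for which I know of no convergence proof for general data with shocks.

### 1.2 Results

Fix $\gamma>1$ and an interaction range $R\in\{1,2,\dots,\infty\}$. Put
$$\theta=\frac{\gamma-1}{2},\qquad b=\frac{\gamma+1}{2}.$$
Unit masses at $\xi_1<\dots<\xi_N$ obey

$$\xi_i''=\sum_{j<i}F_{ji}-\sum_{l>i}F_{il},\qquad F_{jl}=r_{jl}^{-\gamma}-\omega_{jl}\,\delta_{jl}, \tag{2}$$

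where $r_{jl}=\xi_l-\xi_j$ and $\delta_{jl}=\xi_l'-\xi_j'$. The sums run over *bonds*: those $(j,l)$ with $1\le j<l\le N$ and $l-j\le R$. For $R=\infty$, all particles interact. The friction coefficients may be any locally Lipschitz functions of the state such that

$$\alpha\, r_{jl}^{-b}\le \omega_{jl}\le A\, r_{jl}^{-b} \tag{3}$$

for fixed $0<\alpha\le A$. The stiffness of a bond is $\gamma r^{-2b}$, so (3) says that its damping ratio is bounded above and below. This ratio may be arbitrarily small.

Let $h=1/N$, $x_i(t)=h\xi_i(t/h)$ and $u_i=\dot x_i$. As in [1], define
$$\rho^N=\rho_i:=\frac{h}{x_{i+1}-x_i},\qquad u^N=u_i\qquad\text{on }[x_i,x_{i+1}),$$
and set both to zero elsewhere. The energy per particle is
$$H_N=h\sum_i \frac{u_i^2}{2}+h\sum_{\rm bonds}\frac{r_{jl}^{1-\gamma}}{\gamma-1}.$$
It is nonincreasing, so particles never collide and solutions are global.

The macroscopic pressure and specific internal energy will be
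$$p=Z\rho^\gamma,\qquad e=\frac{Z\rho^{\gamma-1}}{\gamma-1},\qquad Z=\sum_{n\le R}n^{1-\gamma}.$$
With $m=\rho u$, the energy density and flux are $\eta^*(\rho,m)=\frac12\rho u^2+\rho e$ and $q^*=u(\eta^*+p)$.

**Theorem 1.** *Let $\gamma>1$ and $R<\infty$, or let $\gamma>5$ and $R=\infty$. Assume (3), $\sup_N H_N(0)<\infty$, and*
$$h\sum_i(1,u_i(0))\,\boldsymbol\delta_{x_i(0)}\to(\rho_0,m_0)\in L^1(\mathbb R)^2\quad\text{in }\mathcal D'(\mathbb R).$$
*Then every subsequence has a further subsequence along which the following hold.*

**(a)** *$(\rho^N,\rho^Nu^N)\to(\rho,\rho u)$ strongly in $L^1_{\rm loc}([0,\infty)\times\mathbb R)$. The empirical measures $h\sum_i(1,u_i)\boldsymbol\delta_{x_i}$ converge to the same limit in $\mathcal D'(\mathbb R)$, locally uniformly in time.*

**(b)** *The limit is a global weak solution of (1) with data $(\rho_0,m_0)$. It satisfies $\int\eta^*dx\le\limsup H_N(0)$ for a.e. $t$, and $\rho^{\gamma+1}+\rho^{\gamma+\theta}+\rho|u|^3\in L^1_{\rm loc}([0,\infty)\times\mathbb R)$.*

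**(c)** *The entropy inequality $\eta^*_t+q^*_x\le0$ holds in $\mathcal D'((0,\infty)\times\mathbb R)$. If also $\limsup H_N(0)\le\int\eta^*(\rho_0,m_0)\,dx$, then*
$$\iint(\eta^*\varphi_t+q^*\varphi_x)\,dx\,dt+\int\eta^*(\rho_0,m_0)\,\varphi(0,x)\,dx\ge0$$
*for all nonnegative $\varphi\in C_c^\infty([0,\infty)\times\mathbb R)$.*

*Every $(\rho_0,m_0)$ with unit mass and finite energy is the limit of particle data satisfying all these hypotheses.*

No local equilibrium is assumed initially. The data may oscillate at the particle scale.

The continuous-time von Neumann–Richtmyer scheme, with Landshoff's linear term, is the case $R=1$ of (2) with
$$F_{i,i+1}=p(\rho_i)-C_1\rho_i\sqrt{p'(\rho_i)}\,(u_{i+1}-u_i)+C_2\,\rho_i\,(u_{i+1}-u_i)_-^2 . \tag{4}$$

**Theorem 2.** *Theorem 1 holds for the scheme (4), for all $\gamma>1$, $C_1>0$ and $C_2\ge0$. If $C_1=1$, $C_2=0$, and the initial $\rho_i,u_i$ are bounded uniformly in $N$, then they remain so for all time, and the limit is bounded.*

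**Scope.** The model is one-dimensional and discards the heat produced by friction, which is why the limit is isentropic. Subsequences are used because no uniqueness theorem for (1) is available in this class. Theorem 2 does not cover time discretisation or the purely quadratic viscosity $C_1=0$.

### 1.3 Method

The one deep external input is the compensated compactness theorem for (1), stated in Section 7. The difficulty is to verify its hypotheses. Here the viscosity acts at the scale of the particle spacing, so discretisation errors are as large as the dissipation. Moreover, neighbouring gaps need not be comparable. Three observations overcome this.

1. Friction also damps density oscillations, and each interaction range contributes with the right sign (Section 3). The functional used is a lattice relative of the estimates of Kanel' and Bresch–Desjardins [26, 27]. On the lattice it is controlled by the energy alone.
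2. We evaluate the entropies at a density defined by each particle's actual potential energy. All errors are then bounded by the dissipation, uniformly down to vacuum (Section 4).
3. The errors without a sign involve only the mean oscillation of $\psi''$, where $\psi$ generates the entropy. A logarithmic truncation then gives the local energy inequality, without any equi-integrability of the energy flux (Section 7).

## 2. Notation

Implicit constants in $\lesssim$ and $\asymp$ never depend on $N$. They may depend on $\gamma,R,\alpha,A$, on $\sup H_N(0)$, and on the space-time box considered.

**Thermodynamic variables.** Put
$$k=\frac{\sqrt{p'(\rho)}}{\theta},\qquad a=\rho\sqrt{p'(\rho)},\qquad y=k\sqrt a .$$
From now on $p,e,a,y$ are regarded as functions of $k$. Each is a constant multiple of a positive power of $k$, and
$$a\asymp\rho^b\asymp k^{1+1/\theta},\qquad \frac{dp}{dk}=a,\qquad e=\frac{\theta k^2}{2\gamma},\qquad e'(k)=\frac pa .$$
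Hence, for $0\le k\le K$,
$$(y(K)-y(k))^2\asymp a(K)(K-k)^2\asymp(p(K)-p(k))(K-k). \tag{5}$$

**Cells.** For $1\le i<N$ let $v_i=1/\rho_i$, $\delta_i=u_{i+1}-u_i$ and $k_i=k(\rho_i)$. For all other $i\in\mathbb Z$ let $\rho_i=k_i=0$ and $v_i=\infty$. Then $h\dot v_i=\delta_i$ and $h\dot k_i=-a(k_i)\delta_i$ for $1\le i<N$.

**Pairs.** A *pair* is any $I=(j,l)\in\mathbb Z^2$ with length $n=|I|=l-j$ between $1$ and $R$. The letters $j,l,n$ always refer to $I$. Sums involving $r_I$ or $\omega_I$ run over bonds. Put $c_n=n^{-\gamma}/Z$, so that $\sum_{n\le R} nc_n=1$.

For a bond, let $k_I$ be the value of $k$ at density $n/r_I$. For other pairs let $k_I=0$. In both cases $k_I$ lies between the minimum and maximum of $k_j,\dots,k_{l-1}$. Put $f_I=c_np(k_I)$. For bonds,
$$f_I=r_I^{-\gamma},\qquad r_I^{-b}\asymp n^{-b}a(k_I).$$
Jensen's inequality gives, for $s>0$,
$$\sum_{|I|=n}r_I^{-s}\le n^{-s}\sum_i\rho_i^s. \tag{6}$$
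The assumptions on $(\gamma,R)$ give
$$\sum_{n\le R}n^{2-b}<\infty,\qquad \sum_{n\le R}n^3c_n<\infty. \tag{7}$$

**The energy variable.** Define $\kappa_j\ge0$ by
$$\kappa_j^2=\sum_{n\le R} nc_n\,k_{(j,j+n)}^2,\qquad\text{that is,}\qquad e(\kappa_j)=\sum_{l>j}\frac{r_{jl}^{1-\gamma}}{\gamma-1}. \tag{8}$$
Then $H_N=h\sum_i(u_i^2/2+e(\kappa_i))$ and $k_i\lesssim\kappa_i$. With $\Lambda_i=1+|u_i|+\kappa_i$, we have at all times
$$h\sum_{i=1}^N\Lambda_i^2\lesssim1. \tag{9}$$

**Oscillation.** To a pair $I$ attach the list $k_{j-1},\dots,k_l,\kappa_j,\kappa_l$. Let $K_I$ be its maximum, let $\sigma_I$ be its maximum minus its minimum, and put
$$Y_I=\sigma_I\sqrt{a(K_I)}.$$
By (5), $Y_I$ is comparable to the oscillation of $y$ over the list.

Call $I$ *regular* if $\sigma_I<\varepsilon_0K_I$, where $\varepsilon_0=\varepsilon_0(\gamma)\in(0,\frac12)$ is fixed in Section 5. Let $\chi_I=1$ for regular pairs and $\chi_I=0$ otherwise. A pair that is not a bond has a zero in its list, so regular pairs are bonds. Also,
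$$K_I\lesssim\sigma_I\quad\text{and}\quad y(K_I)\lesssim Y_I\qquad\text{if $I$ is irregular.} \tag{10}$$

## 3. Dissipation

Define
$$D_1=\sum_I\omega_I\delta_I^2,\qquad D_2=\sum_{i\in\mathbb Z}\big(y(k_i)-y(k_{i-1})\big)^2,\qquad D=D_1+D_2 .$$
For any numbers $z_i$, equation (2) gives
$$h\sum_iz_i\dot u_i=\sum_IF_I(z_l-z_j). \tag{11}$$
Taking $z_i=u_i$ and using $h\dot r_I=\delta_I$, we get $\dot H_N=-D_1$.

**Lemma 1.** *We have $\sum_{|I|=n}Y_I^2\lesssim n^2D_2$. Consequently $\sum_In^{-b}Y_I^2\lesssim D_2$.*

*Proof.* By Cauchy–Schwarz, the squared oscillations of $y(k_i)$ over all windows of $n+2$ consecutive indices sum to at most $(n+1)^2D_2$. So it suffices to show
$$\sum_j|y(\kappa_j)-y(k_j)|^2\lesssim D_2 .$$
If $R<\infty$, this holds because $\kappa_j$ lies between the extremes of $k_j,\dots,k_{j+R-1}$.

If $R=\infty$, then $k^2$ is a multiple of $y^s$ with $s=4\theta/(1+3\theta)\in[1,2]$. By (8), $y(\kappa_j)$ is the $\ell^s$ norm of $(y(k_{(j,j+n)}))_n$ for the probability weights $nc_n$. The triangle and Hölder inequalities give
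$$|y(\kappa_j)-y(k_j)|^2\le\sum_nnc_n\,|y(k_{(j,j+n)})-y(k_j)|^2.$$
The sum over $j$ is $\lesssim\sum_n n^3c_nD_2$. Now use (7). ∎

By (3) and Young's inequality, for every $M\ge1$,
$$\omega_I|\delta_I|\sigma_I\le M\omega_I\delta_I^2+\frac CM\,n^{-b}Y_I^2. \tag{12}$$

**Lemma 2.** $\displaystyle\int_0^\infty D\,dt\lesssim H_N(0)$.

*Proof.* The bound for $D_1$ is the energy identity. Let
$$\Theta=h\sum_{i=1}^Nu_i(k_i-k_{i-1})=-h\sum_{i=1}^{N-1}k_i\delta_i .$$
Then $|\Theta|\lesssim H_N$, and by (11)
$$\dot\Theta=\sum_{i=1}^{N-1}a(k_i)\delta_i^2+\sum_I(f_I-\omega_I\delta_I)\big[(k_l-k_j)-(k_{l-1}-k_{j-1})\big].$$
The first sum is $\lesssim D_1$. The bracket is at most $2\sigma_I$ in modulus. By (12) and Lemma 1, friction therefore contributes at most $2MD_1+CD_2/M$.

After summation by parts, the terms with $f_I$ and $|I|=n$ equal
$$\sum_{j\in\mathbb Z}\big(f_{(j,l)}-f_{(j+1,l+1)}\big)(k_l-k_j),\qquad l=j+n.$$
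Every summand is nonpositive:

* If both pairs are bonds, then $r_{j+1,l+1}-r_{jl}=v_l-v_j$. The first factor has the sign of $v_l-v_j$, and the second has the opposite sign.
* If only $(j,l)$ is a bond, then $l=N$ and $k_l=0$.
* If only $(j+1,l+1)$ is a bond, then $j=0$ and $k_j=0$.

For $n=1$ the sum is $-c_1\sum_j(p(k_{j+1})-p(k_j))(k_{j+1}-k_j)$, which is at most $-cD_2$ by (5). For large $M$ we obtain $\dot\Theta\le CD_1-\frac c2D_2$. Integrate in time. ∎

## 4. A microscopic balance law for the weak entropies

Let $\lambda=\frac{1-\theta}{2\theta}>-\frac12$. Let $\mu_0$ and $\mu_1$ be the probability measures on $[-1,1]$ with densities proportional to $(1-s^2)^\lambda$ and $(1-s^2)^{\lambda+1}$. Integration by parts gives
$$\int s\,g(s)\,d\mu_0=\frac\theta\gamma\int g'\,d\mu_1,\qquad (1-s^2)\,d\mu_0=\Big(1-\frac\theta\gamma\Big)d\mu_1. \tag{13}$$

For $\psi\in C^2(\mathbb R)$ with $\psi''$ bounded, define the following functions of $(k,u)$:
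$$E=\int\psi(u+ks)\,d\mu_0,\qquad W=E_u,\qquad V=\int\psi'(u+ks)\,d\mu_1,$$
$$Q=pV,\qquad \Psi=p(W-V).$$
The weak entropy pairs of (1), see [17], are
$$\eta^\psi=\rho E,\qquad q^\psi=\rho\int(u+\theta ks)\,\psi(u+ks)\,d\mu_0=u\eta^\psi+Q. \tag{14}$$
The choices $\psi=1$, $s$ and $s^2/2$ give mass, momentum and $(\eta^*,q^*)$.

Apply (13) to $g=\psi(u+ks)$ and to $g=s\psi'(u+ks)$. The first choice gives the last equality in (14), and the second gives $W-V=e'V_k$. The choice $g=\psi'(u+ks)$ gives $E_k=e'V_u$. It follows that
$$Q_u=aE_k,\qquad Q_k=aW,\qquad d\Psi=p\,\beta,\quad\text{where }\beta:=dW-V_u\,du. \tag{15}$$

Define the mean oscillation
$$B=B(\psi)=\sup_{k>0,\ u\in\mathbb R}\ \inf_{c\in\mathbb R}\int|\psi''(u+ks)-c|\,d\mu_0\ \le\ \|\psi''\|_\infty .$$
Each of $W_k$, $V_k$, $W_u-V_u$ and $kV_{uu}$ is the integral of $\psi''(u+ks)$ against a signed measure of total mass zero dominated by $C\mu_0$. For $kV_{uu}$, its density is minus the derivative of the density of $\mu_1$. Hence
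$$|W_k|+|V_k|+|W_u-V_u|+k|V_{uu}|\lesssim B,\qquad |\Psi|\lesssim By^2. \tag{16}$$
In particular, the coefficients of the one-form $\beta$ are $O(B)$.

Write $E_i,W_i,V_i,\Psi_i$ for the values at $(\kappa_i,u_i)$. For bonds define
$$g_I=f_IW_l-\chi_Ic_n\Psi_l,\qquad G_i=\sum_{I:\ j\le i<l}\big(g_I-\omega_I\delta_IW_l\big),$$
and put $g_I=0$ for other pairs. Note that $G_0=G_N=0$.

**Lemma 3.** *For $1\le i\le N$,*
$$h\dot E_i+G_i-G_{i-1}=S_i-d_i,$$
*where*
$$\sum_i|S_i|\lesssim B(\psi)\,D,\qquad\sum_i|d_i|\le\|\psi''\|_\infty D_1 .$$
*The implicit constant does not depend on $\psi$. If $\psi$ is convex, then $d_i\ge0$.*

*Proof.* From $E_k=e'V_u$ and (8),
$$h\dot E_i=W_i\Big(\sum_{j<i}F_{ji}-\sum_{l>i}F_{il}\Big)-V_u(\kappa_i,u_i)\sum_{l>i}f_{(i,l)}\delta_{il}.$$
Adding $G_i-G_{i-1}$ gives the exact identity
$$h\dot E_i+G_i-G_{i-1}=\sum_{I=(i,l)}\big[\Delta_I-\omega_I\delta_I(W_l-W_i)\big]+\Psi_i\sum_nc_n\big(\chi_{(i-n,i)}-\chi_{(i,i+n)}\big), \tag{17}$$
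where the first sum is over bonds and
$$\Delta_I=f_I\big(W_l-W_j-V_u(\kappa_j,u_j)\delta_I\big)-\chi_Ic_n(\Psi_l-\Psi_j).$$
Set
$$d_i=\sum_{I=(i,l)}\omega_I\delta_I\big(W(\kappa_i,u_l)-W(\kappa_i,u_i)\big).$$
This has the stated sign and bound. Three kinds of terms remain in $S_i$.

*Friction.* We have $|W(\kappa_l,u_l)-W(\kappa_j,u_l)|\lesssim B\sigma_I$. By (12) and Lemma 1, these terms sum to $O(BD)$.

*The last term of (17).* A summand vanishes unless one of its two pairs, say $I$, is irregular. In that case $|\Psi_i|\lesssim BY_I^2$ by (10) and (16). The total is $\lesssim B\sum_Ic_nY_I^2\lesssim BD_2$.

*The defects $\Delta_I$.* Let $\Gamma$ be the polygonal path $(\kappa_j,u_j)\to(\kappa_j,u_l)\to(\kappa_l,u_l)$. By (15),
$$\Delta_I=c_n\int_\Gamma\big(p(k_I)-\chi_I\,p(k)\big)\beta+f_I\big[V(\kappa_j,u_l)-V(\kappa_j,u_j)-V_u(\kappa_j,u_j)\delta_I\big].$$
By (8), $\kappa_j\gtrsim r_I^{-\theta}$. So by (16) the second term has modulus
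$$\lesssim Bf_I\delta_I^2/\kappa_j\lesssim Br_I^{-b}\delta_I^2\lesssim B\omega_I\delta_I^2 .$$
On $\Gamma$ we have
$$|p(k_I)-\chi_Ip(k)|\lesssim a(k_I)\sigma_I .$$
For regular $I$ this follows from the mean value theorem. For irregular $I$ it follows from $p(k_I)\lesssim a(k_I)K_I$ and (10). The first term therefore has modulus
$$\lesssim Bc_na(k_I)\,\sigma_I(\sigma_I+|\delta_I|)\lesssim B\big(c_nY_I^2+\omega_I\delta_I^2\big).$$
Sum over $I$ and use Lemma 1. ∎

## 5. Higher integrability

Put $\ell_I=\min(hr_I,1)$ and $\phi=\arctan$.

**Lemma 4.** *For every $T>0$,*
$$\int_0^Th\sum_i\rho_i^\gamma\,dt\lesssim1,\qquad\int_0^Th\sum_In\,\omega_I|\delta_I|\,dt\lesssim h^{1/2}, \tag{18}$$
$$\int_0^T\sum_I\ell_I\,\omega_I|\delta_I|\,\Lambda_l\,dt\to0, \tag{19}$$
$$\int_0^T\Big[h\sum_i\phi'(x_i)|u_i|^3+\sum_{i<N}\big(\phi(x_{i+1})-\phi(x_i)\big)\rho_i^{\gamma+\theta}\Big]dt\lesssim1. \tag{20}$$

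*Proof of (18).* Let $\Pi=h\sum\rho_i^\gamma$. By Cauchy–Schwarz, (6), (7) and $b<\gamma$,
$$h\sum_In\,\omega_I|\delta_I|\lesssim hD_1^{1/2}\Big(\sum_i\rho_i^b\Big)^{1/2}\le(hD_1)^{1/2}(1+\Pi)^{1/2}.$$
By (11),
$$\frac d{dt}\,h^2\sum_ii\,u_i=h\sum_InF_I\ge\Pi-h\sum_In\,\omega_I|\delta_I|.$$
The differentiated quantity is bounded by (9). Thus $\int_0^T\Pi\lesssim1+h^{1/2}(T+\int_0^T\Pi)^{1/2}$, and both bounds follow.

*Proof of (19).* By Cauchy–Schwarz, it suffices to show that $\sum_I\ell_I^2r_I^{-b}\Lambda_l^2\to0$ uniformly in time.

If $b\le2$, then $R<\infty$ and $\ell_I^2r_I^{-b}\le h^b$. By (9), the sum is $O(h^{b-1})$.

If $b>2$, the energy bound gives $v_i\gtrsim h^{1/(2\theta)}$ for all $i$. Hence $\ell_I^2r_I^{-b}\le h^2r_I^{2-b}\lesssim h^{3/2}n^{2-b}$. By (7) and (9), the sum is $O(h^{1/2})$.

*Proof of (20).* Following [17], we use an odd generator. Let $\psi(0)=0$ and $\psi'(s)=\sqrt{1+s^2}$. Since $\mu_0,\mu_1$ are even, we have $W_i\asymp V_i\asymp\Lambda_i$, $W\ge|u|$ and $E(k,0)=0$. Consequently
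$$|E_i|\lesssim\Lambda_i^2,\qquad u_iE_i\ge\tfrac12|u_i|^3.$$
For an irregular bond, $g_I=f_IW_l$. For a regular bond, $c_np(\kappa_l)=f_I(1+O(\varepsilon_0))$, so $g_I=f_I(V_l+O(\varepsilon_0)\Lambda_l)$, with constants depending only on $\gamma$. We fix $\varepsilon_0$ so small that $g_I\gtrsim f_I\Lambda_l$ for all bonds.

By Lemma 3,
$$\frac d{dt}\,h\sum_i\phi(x_i)E_i=h\sum_i\phi'(x_i)u_iE_i+\sum_I\big(\phi(x_l)-\phi(x_j)\big)\big(g_I-\omega_I\delta_IW_l\big)+O(D).$$
The differentiated quantity is bounded by (9), and $0\le\phi(x_l)-\phi(x_j)\lesssim\ell_I$. Integrate and use (19) and Lemma 2. This gives (20) with $p(k_i)\kappa_{i+1}$ in place of $\rho_i^{\gamma+\theta}$.

Finally, for $I=(i,i+1)$,
$$\rho_i^{\gamma+\theta}\asymp p(k_i)k_i\lesssim p(k_i)\kappa_{i+1}+Y_I^2 .$$
Indeed, the first term suffices if $I$ is regular, and the second if it is not. Since $\phi$ is bounded, Lemmas 1 and 2 finish the proof. ∎

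## 6. The entropy balance in Eulerian form

Near vacuum a single cell can have macroscopic length, so we truncate. Let $L=\log N$. Call the cell $[x_i,x_{i+1})$ *short* if $v_i<L$ and *long* otherwise. The last cell $[x_N,\infty)$ is long.

Let $(\hat\rho,\hat u)$ equal $(\rho_i,u_i)$ on short cells and zero elsewhere. Since $\rho^N\le1/L$ on long cells, (9) gives
$$(\rho^N-\hat\rho,\ \rho^Nu^N-\hat\rho\hat u)\to0\quad\text{in }L^1_{\rm loc}. \tag{21}$$
By (18) and (20),
$$\hat\rho^{\gamma+1}+\hat\rho^{\gamma+\theta}+\hat\rho|\hat u|^3\quad\text{is bounded in }L^1_{\rm loc}. \tag{22}$$
Here and below $L^1_{\rm loc}$ refers to $[0,\infty)\times\mathbb R$. Write $(\hat\eta,\hat q)$ for the pair (14) evaluated at $(\hat\rho,\hat u)$.

Let $\tilde v_i=\min(v_i,L)$ and $J_i=[x_i,x_i+h\tilde v_i)$ for $1\le i\le N$. At the point $x_i+\zeta h\tilde v_i$ of $J_i$, with $0\le\zeta<1$, define
$$\tilde\eta=\frac{E_i}{\tilde v_i},\qquad\tilde u=u_i+\zeta h\frac{d\tilde v_i}{dt},\qquad\tilde G=(1-\zeta)G_{i-1}+\zeta G_i .$$
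On the rest of cell $i$ put $\tilde\eta=0$ and $\tilde G=G_i$. To the left of $x_1$ put both equal to zero. Let $\tilde q=\tilde\eta\tilde u+\tilde G$.

The field $\tilde u$ transports the intervals $J_i$, and $\tilde G$ is continuous in $x$. Lemma 3 therefore gives the exact identity
$$\tilde\eta_t+\tilde q_x=\sum_i(S_i-d_i)\frac{\mathbf 1_{J_i}}{|J_i|}. \tag{23}$$
By Lemma 2, the right side is bounded in $L^1((0,\infty)\times\mathbb R)$.

**Lemma 5.** *If $\psi'$ and $\psi''$ are bounded, then $(\tilde\eta-\hat\eta,\ \tilde q-\hat q)\to0$ in $L^1_{\rm loc}$.*

*Proof.* Work in $[0,T]\times[-X,X]$, and let constants depend on $\psi$. The functions $E_k,W,V$ are bounded, and $|E_i|\lesssim\Lambda_i$. Put $Q_i=Q(k_i,u_i)$. Steps 1 and 2 treat $\tilde\eta$ and $\tilde\eta\tilde u$. Steps 3 and 4 treat $\tilde G$.

*Step 1: short cells.* The integral of $|\tilde\eta-\hat\eta|+|\tilde\eta\tilde u-\hat\eta\hat u|$ over the short cells is
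$$\lesssim h\sum_{\rm short}\Lambda_i\big(|\kappa_i-k_i|+|\delta_i|\big)\lesssim\Big(h\sum_i|\kappa_i-k_i|^2\Big)^{1/2}+(hL^bD_1)^{1/2}.$$
Since $|\kappa_i-k_i|^{3+1/\theta}\lesssim Y_{(i,i+1)}^2$, Lemmas 1 and 2 give
$$\int_0^Th\sum_i|\kappa_i-k_i|^{3+1/\theta}dt\lesssim h .$$
So both terms tend to zero in $L^1(0,T)$.

*Step 2: long cells.* Let $\sum'$ run over the long cells for which $J_i$ meets $[-X,X]$. These $J_i$ are disjoint and have length $hL\le1$. Hence $h\sum'1\lesssim1/L$ and $|x_i|\le X+1$. By Hölder's inequality and (9), their contribution to $\int(|\tilde\eta|+|\tilde\eta\tilde u|)\,dx$ is
$$\lesssim h{\sum}'\Lambda_i(1+|u_i|)\lesssim L^{-1/6}\Big(h{\sum}'(1+|u_i|)^3\Big)^{1/3}.$$
This tends to zero in $L^1(0,T)$ by (20).

*Step 3: the flux on the intervals $J_i$.* We claim that
$$\int_0^Th\sum_{i=1}^N\big(|G_i-Q_i|+|G_{i-1}-Q_i|\big)\,dt\lesssim h^{1/2}. \tag{24}$$
The friction terms in $G_i$ and $G_{i-1}$ satisfy this bound by (18). The weights $c_n$ sum to one over the pairs with $j\le i<l$, and also over those with $j<i\le l$. It remains to sum $|g_I-c_nQ_i|$ over $1\le i\le N$ and pairs with $j\le i\le l$.

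For bonds let $U_I=\sum_{j\le i'<l}\sqrt{a(k_{i'})}\,|\delta_{i'}|$, so that $\sum_{|I|=n}U_I^2\lesssim n^2D_1$. If $I$ is regular, then
$$g_I=c_n\big[(p(k_I)-p(\kappa_l))W_l+Q(\kappa_l,u_l)\big].$$
By (15), $|\nabla Q|\lesssim a$. Thus
$$|g_I-c_nQ_i|\lesssim c_na(K_I)\big(\sigma_I+|u_l-u_i|\big)\lesssim c_n\sqrt{a(k_i)}\,(Y_I+U_I).$$
If $I$ is irregular, then $p\lesssim y+y^2$ and (10) give
$$|g_I-c_nQ_i|\lesssim c_np(K_I)\lesssim c_n(Y_I+Y_I^2).$$
For each $n$, apply Cauchy–Schwarz separately to each of the $n+1$ values of $i-j$. By Lemma 1, $h$ times the total is
$$\lesssim\sum_nn^3c_n\Big[(hD)^{1/2}\Big(h\sum_{i=1}^N(1+a(k_i))\Big)^{1/2}+hD\Big].$$
Since $a(k_i)\lesssim1+\rho_i^\gamma$, claim (24) follows from (7), (18) and Lemma 2.

As $|J_i|\le hL$, we conclude that
$$\int_0^T\sum_i\int_{J_i}|\tilde G-Q_i|\,dx\,dt\lesssim Lh^{1/2}\to0 .$$
On short cells $\hat q-\hat u\hat\eta=Q_i$. On long cells $\hat q=0$ and $|Q_i|\lesssim L^{-\gamma}$.

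*Step 4: the flux on the rest of the long cells.* For every bond, $|g_I|\lesssim f_I$. A bond spanning a long cell has $r_I\ge L$. So the remaining part of $\int_{-X}^X|\tilde G|\,dx$ is
$$\lesssim h\sum_{r_I\ge L}r_I^{1-\gamma}+\sum_I\big|[x_j,x_l]\cap[-X,X]\big|\,\omega_I|\delta_I|. \tag{25}$$
By (6) and (9), the first term is $\lesssim\sum_{n\le R}\min(L^{1-\gamma},n^{1-\gamma})$, which tends to zero. The second tends to zero in $L^1(0,T)$ by (19). ∎

## 7. Proof of Theorem 1

We use the finite-energy compactness theorem of Chen and Perepelitsa [20, §§5–7], which builds on [15–19]. They apply it to Navier–Stokes solutions, but the proof uses only the properties listed below. The constant in the pressure law can be changed by rescaling $\rho$.

**Compactness theorem.** *Let $\gamma>1$. Let $(\rho^N,u^N)$, with $\rho^N\ge0$, be measurable functions on $(0,\infty)\times\mathbb R$ with uniformly bounded mass and energy. Assume that $(\rho^N)^{\gamma+1}+(\rho^N)^{\gamma+\theta}+\rho^N|u^N|^3$ is bounded in $L^1_{\rm loc}$. Assume also that, for every $\psi\in C_c^2(\mathbb R)$, the distributions $\partial_t\eta^\psi+\partial_xq^\psi$ along the sequence are precompact in $H^{-1}_{\rm loc}$. Then a subsequence of $(\rho^N,\rho^Nu^N)$ converges almost everywhere.*

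### Step 1: compactness of the entropy production

Let $\psi\in C_c^2$. Clearly $|\eta^\psi|\lesssim\rho$. The set of $s$ with $u+ks\in\operatorname{supp}\psi$ lies in an interval of length $C/k$, so its $\mu_0$-measure is $\lesssim k^{-\min(1,1+\lambda)}$. Write $u+\theta ks=(u+ks)+(\theta-1)ks$ in (14). This gives
$$|q^\psi|\lesssim\rho\quad(\gamma\le3),\qquad|q^\psi|\lesssim\rho+\rho^{(\gamma+1)/4}\quad(\gamma>3).$$
By (22), $\hat{\mathbf a}=(\hat\eta,\hat q)$ is bounded in $L^r_{\rm loc}$ with $r=\min(\gamma+1,4)>2$.

We now use a variant of Murat's lemma [28]. Let $\tilde{\mathbf a}=(\tilde\eta,\tilde q)$ and $\varphi\in C_c^\infty((0,\infty)\times\mathbb R)$. With all operators acting in $(t,x)\in\mathbb R^2$,
$$\nabla\Delta^{-1}\operatorname{div}(\varphi\hat{\mathbf a})=\nabla\Delta^{-1}\operatorname{div}\big(\varphi(\hat{\mathbf a}-\tilde{\mathbf a})\big)+\nabla\Delta^{-1}\operatorname{div}(\varphi\tilde{\mathbf a}).$$

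* The left side is bounded in $L^r$, by the Calderón–Zygmund inequality.
* The first term on the right tends to zero in measure, by Lemma 5 and the weak $(1,1)$ inequality.
* By (23), the last term is the convolution of a locally integrable kernel with functions that are bounded in $L^1$ and supported in a fixed compact set. It is therefore locally precompact in $L^1$.

Since $r>2$, the left side is locally precompact in $L^2$. Taking its divergence shows that $\hat\eta_t+\hat q_x$ is precompact in $H^{-1}_{\rm loc}$.

### Step 2: the Euler equations

By the compactness theorem, $(\hat\rho,\hat\rho\hat u)\to(\rho,m)$ a.e. along a subsequence. By (22) the convergence also holds in $L^1_{\rm loc}$. The energy bound forces $m=0$ a.e. on $\{\rho=0\}$, so we may write $m=\rho u$. Now (21) gives the strong convergence in (a), and Fatou's lemma gives the integrability in (b).

Let $\psi'$ and $\psi''$ be bounded. Then
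$$|\eta^\psi|+|q^\psi|\lesssim\rho^{1/3}\big(\rho(1+|u|+k)^3\big)^{2/3}.$$
By (22) and Hölder's inequality, $(\hat\eta,\hat q)$ is locally equi-integrable and tends to zero in $L^1_{\rm loc}$ on $\{\rho=0\}$. On $\{\rho>0\}$ it converges a.e. With Lemma 5 we obtain
$$(\tilde\eta,\tilde q)\to(\eta^\psi,q^\psi)(\rho,u)\quad\text{in }L^1_{\rm loc}. \tag{26}$$

For $\psi=1$ and $\psi=s$, the right side of (23) vanishes. Moreover, for $\varphi\in C_c^\infty(\mathbb R)$,
$$\int\tilde\eta\,\varphi\,dx=h\sum_iE_i\,\varphi(x_i)+O(hL).$$
The left side converges at $t=0$ by hypothesis. Its time derivative $\int\tilde q\varphi'dx$ converges in $L^1(0,T)$ by (26). This proves the rest of (a). It also shows that $(\rho,m)$ solves (1), is weakly continuous in time, and has initial value $(\rho_0,m_0)$.

### Step 3: the entropy inequality

Define $\psi_\varepsilon$ by $\psi_\varepsilon(0)=\psi_\varepsilon'(0)=0$ and
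$$\psi_\varepsilon''(s)=\big(1-\varepsilon\log\max(1,|s|)\big)_+ .$$
It is convex, its first two derivatives are bounded, and $0\le\psi_\varepsilon\uparrow s^2/2$ as $\varepsilon\downarrow0$.

We claim that $B(\psi_\varepsilon)\lesssim\varepsilon$. For $|s|\le1$,
$$|\psi_\varepsilon''(u+ks)-\psi_\varepsilon''(|u|+k)|\le\varepsilon\log\frac{|u|+k}{|u+ks|}.$$
If $|u|\ge2k$, the logarithm is at most $\log3$. Otherwise it is at most $\log(3/|s+u/k|)$, which is bounded in $L^2(-1,1)$ uniformly in $|u/k|\le2$. The density of $\mu_0$ is in $L^2$ because $\lambda>-\frac12$. The claim follows.

Pass to a subsequence along which the initial energy measures $h\sum_i(u_i^2/2+e(\kappa_i))\boldsymbol\delta_{x_i}$ converge vaguely to a measure $\nu$. For $\psi=\psi_\varepsilon$ we have $d_i\ge0$ and $0\le E_i\le u_i^2/2+e(\kappa_i)$. Test (23) with a nonnegative $\varphi\in C_c^\infty([0,\infty)\times\mathbb R)$ and let $N\to\infty$. Lemmas 2 and 3 and (26) give
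$$\iint\big(\eta^{\psi_\varepsilon}\varphi_t+q^{\psi_\varepsilon}\varphi_x\big)\,dx\,dt+\int\varphi(0,\cdot)\,d\nu\ge-C\varepsilon\|\varphi\|_\infty .$$
Both $\eta^{\psi_\varepsilon}$ and $q^{\psi_\varepsilon}$ are dominated by $C\rho(1+|u|+k)^3\in L^1_{\rm loc}$. Letting $\varepsilon\to0$ yields
$$\iint(\eta^*\varphi_t+q^*\varphi_x)\,dx\,dt+\int\varphi(0,\cdot)\,d\nu\ge0. \tag{27}$$
This proves the first assertion of (c). The same two limits applied to $\int\tilde\eta\,dx\le H_N(0)$ give the energy bound in (b).

By approximation, we may take $\varphi=(1-t/\tau)_+\varphi_0(x)$ in (27), with $\varphi_0\ge0$. Let $\tau\to0$. Weak continuity in time and weak lower semicontinuity of the convex energy give $\eta^*(\rho_0,m_0)\,dx\le\nu$. If $\limsup H_N(0)\le\int\eta^*(\rho_0,m_0)\,dx$, comparison of total masses shows that these measures are equal. This completes (c).

### Step 4: admissible particle data

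Let $(\rho_0,m_0)$ have unit mass and finite energy. Choose $x_i$ and $u_i$ by
$$\int_{-\infty}^{x_i}\rho_0=(i-\tfrac12)h,\qquad u_i=\frac1h\int_{x_i}^{x_{i+1}}m_0\quad(i<N),\qquad u_N=0.$$
By (6) and Jensen's inequality,
$$H_N(0)\le h\sum_i\big(u_i^2/2+e(k_i)\big)\le\int\eta^*(\rho_0,m_0)\,dx .$$
On each of the $N+1$ intervals cut out by the particles, $\int\rho_0\le h$ and $\int|m_0|\lesssim h^{1/2}$. Tested against $\varphi$, the empirical measures therefore differ from $(\rho_0,m_0)$ by $O\big(h^{1/2}(\|\varphi\|_\infty+\|\varphi'\|_{L^1})\big)$. Theorem 1 is proved. ∎

## 8. Proof of Theorem 2

The scheme (4) is (2) with $R=1$ and
$$\omega_{i,i+1}=C_1a(k_i)+C_2\rho_i(\delta_i)_- .$$
The first summand satisfies (3). The second adds the nonnegative stress $\pi_i=C_2\rho_i(\delta_i)_-^2$, and $\sum_i\pi_i|\delta_i|\le D_1$. The upper bound in (3) was used only in (12), in Lemma 4, and for the friction terms in (24) and (25). We check the contribution of $\pi_i$ in each place.

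*Inequality (12).* Let $I=(i,i+1)$. If $\sigma_I\le M|\delta_i|$, then $\pi_i\sigma_I\le M\pi_i|\delta_i|$. Otherwise $\pi_i\sigma_I\lesssim\rho_i\sigma_I^3/M^2\lesssim Y_I^2/M$, because $a=\theta\rho k$. So (12) holds, and with it Lemmas 2 and 3.

*Lemma 4.* In the two identities used there, the new terms are $h\sum\pi_i$ and $\sum(\phi(x_{i+1})-\phi(x_i))\pi_iW_{i+1}$. Both are nonnegative and can be dropped. So Lemma 4 holds with $\omega$ replaced by its first summand.

*Estimates (24) and (25).* We have $\pi_i\lesssim\rho_i^{1/3}(\pi_i|\delta_i|)^{2/3}$. Hölder's inequality and (18) give $\int_0^Th\sum\pi_i\,dt\lesssim h^{2/3}$, which suffices for (24). Let $\ell_i'$ be the length of $[x_i,x_{i+1}]\cap[-X,X]$. Then $\ell_i'\rho_i\le h$ and $\sum(\ell_i')^2\le4X^2$. Hence $\sum\ell_i'\pi_i\lesssim h^{1/3}D_1^{2/3}$, which suffices for (25).

The rest of the proof of Theorem 1 is unchanged.

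Finally, let $C_1=1$ and $C_2=0$. Consider the staggered Riemann invariants $w_i=u_i+k_i$ and $z_i=u_i-k_{i-1}$. Since $p$ is a convex function of $k$ with derivative $a$,
$$h\dot w_i=p(k_{i-1})-p(k_i)-a(k_{i-1})\delta_{i-1}\le a(k_{i-1})(w_{i-1}-w_i),$$
$$h\dot z_i=p(k_{i-1})-p(k_i)+a(k_i)\delta_i\ge a(k_i)(z_{i+1}-z_i).$$
Terms with the factor $a(k_0)=a(k_N)=0$ are absent. Thus $\max_iw_i$ is nonincreasing and $\min_iz_i$ is nondecreasing. This is a two-sided analogue of the discrete maximum principle of [1]. Since $z_i\le u_i\le w_i$ and $k_i\le w_i-z_i$, the uniform bounds follow. ∎
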